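\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\operatorname{PV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\J}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle#1\rangle}

\title[Uniqueness of the fractional Bombieri--De Giorgi--Giusti graph]
{Uniqueness and asymptotic profile of the fractional
Bombieri--De Giorgi--Giusti graph}
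\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every perimeter exponent $0<\sigma<1$ we prove that, up to translations
and dilations, exactly one entire fractional minimal graph in $\R^9$ has the
cylinder over the Simons cone as a blow-down, with a given orientation. No
symmetry or growth condition is assumed. The height of this graph converges
at a power rate to a homogeneous function whose level sets are fractional
minimal hypersurfaces. This answers a question of del Pino and Wei, and
extends to all exponents the asymptotic formula which they obtained for
$\sigma$ close to one. Both results come from an analysis of arbitrary
minimizers asymptotic to the Simons cylinder.
\end{abstract}
\maketitle

\noindent\textbf{Mathematics Subject Classification (2020).}
53A10, 49Q05, 35R11.

\noindent\textbf{Keywords.} Fractional minimal graphs, Simons cone,
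uniqueness, cylindrical tangent cones.

\section{Introduction}

Let $0<\sigma<1$. The first variation of the fractional perimeter of
Caffarelli, Roquejoffre and Savin \cite{CRS} at a set $U\subset\R^N$ is
\[
H_U^\sigma(X)=\PV\int_{\R^N}\frac{\chi_{U^c}(Y)-\chi_U(Y)}{|X-Y|^{N+\sigma}}\dd Y,
\qquad X\in\partial U .
\]
We call $U$ a \emph{minimizer} if it minimizes this perimeter in every ball.
A \emph{blow-down} of $U$ is an $L^1_{\rm loc}$ limit of $U/R_k$ along some
sequence $R_k\to\infty$. A smooth function $F:\R^8\to\R$ is an \emph{entire
solution} if its subgraph $\{(x,t):t<F(x)\}$ has zero curvature. Such a
subgraph is a minimizer \cite{Cabre,CL}.

Write $x=(u,v)\in\R^4\times\R^4$ and $r=|x|$, and put
\[
E=\{|v|>|u|\},\qquad \cC=\partial E,\qquad \bE=E\times\R .
\]
The set $\cC$ is the Simons cone. The classical graph of Bombieri, De Giorgi
and Giusti \cite{BDG} has blow-down $\bE$. For $\sigma$ close to one, del
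Pino and Wei \cite{DPW1} obtained by gluing an entire solution with the
symmetries
\begin{equation}\label{eq:sym}
F(Au,Bv)=F(u,v)\quad(A,B\in O(4)),\qquad F(v,u)=-F(u,v).
\end{equation}
They also showed that its rescalings converge, away from $\cC$, to a
homogeneous function. In a second paper they used barriers to reach all
exponents.

\begin{theoremA}[{\cite[Theorems 1.1, 1.2 and Section 4]{DPW2}}]
Let $0<\sigma<1$. The set $E$ is a minimizer in $\R^8$, and $r^{-m_\sigma}$
is a Jacobi field on $\cC$ for some $m_\sigma\in(1,2)$. Put
$p_\sigma=1+m_\sigma$ and $\Theta(x)=r^{p_\sigma-2}(|v|^2-|u|^2)$. There are
an entire solution $F^0$ satisfying \eqref{eq:sym} and constants $c,C>0$
such that
\begin{equation}\label{eq:DPW}
c\,\Theta-C\le F^0\le C\,\Theta+C\qquad\hbox{in }E .
\end{equation}
\end{theoremA}

It is left open in \cite[Section 1]{DPW2} whether $R^{-p_\sigma}F^0(Rx)$
converges as $R\to\infty$. One may also ask whether the two constructions
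give the same graph, and whether there are other graphs, possibly without
symmetry, with the same blow-down. Our main result answers these questions.

\begin{theorem}\label{thm:main}
For every $\sigma\in(0,1)$ there are an entire solution $F_\sigma$ and a
continuous function $F_{\infty,\sigma}$, homogeneous of degree $p_\sigma$
and positive in $E$, which satisfy \eqref{eq:sym} and have the following
properties.
\begin{enumerate}
\item[(i)] There are $C,\kappa>0$ such that
\begin{equation}\label{eq:profile}
|F_\sigma(x)-F_{\infty,\sigma}(x)|
\le C\big(1+|x|+|F_{\infty,\sigma}(x)|\big)^{1-\kappa}
\qquad\hbox{for all }x\in\R^8 .
\end{equation}
In particular $R^{-p_\sigma}F_\sigma(Rx)\to F_{\infty,\sigma}(x)$ locally
uniformly in $\R^8$.
\item[(ii)] If $F$ is an entire solution and one blow-down of its subgraph
is $\bE$, then
\[
F(x)=\lambda F_\sigma\big((x-x_0)/\lambda\big)+t_0
\qquad\hbox{for some }\lambda>0,\ x_0\in\R^8,\ t_0\in\R .
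\]
\item[(iii)] If $F$ is a nonconstant entire solution which is bounded from
below in $E$, then the same formula holds with $x_0=0$.
\end{enumerate}
\end{theorem}

The function $F_\sigma$ is a dilation of $F^0$, so its existence is due to
\cite{DPW2}. The new assertions are (i)--(iii). By (ii), the graphs of
\cite{DPW1} and \cite{DPW2} agree up to a similarity. Hence the convergence
to a classical graph as $\sigma\uparrow1$, proved in \cite{DPW1}, holds for
both after normalization.

The sets
\[
E_a=\{F_{\infty,\sigma}>a\},\qquad \bE_a=E_a\times\R\qquad(a\in\R)
\]
are minimizers, with smooth boundary when $a\ne0$. We call the $E_a$
\emph{leaves} and the $\bE_a$ \emph{leaf cylinders}; thus $\bE_0=\bE$.
Assertion (ii) is a case of the next theorem, in which $\partial U$ need not
be a graph.

\begin{theorem}\label{thm:class}
Let $0<\sigma<1$, and let $U\subset\R^9$ be a minimizer having $\bE$ as a
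blow-down. Then $\bE$ is its only blow-down, and one of the following holds.
\begin{enumerate}
\item[(a)] $U$ is a translate of a leaf cylinder.
\item[(b)] $U$ is obtained from the subgraph of $F_\sigma$ by a dilation, a
translation and possibly the reflection $t\mapsto-t$.
\item[(c)] The normal height $h_U$ of $\partial U$ over $\cC\times\R$
satisfies
\[
R^{m_\sigma-2}h_U(Rx,Rt)\longrightarrow
c\,(t^2-c_\sigma r^2)\,r^{-m_\sigma}\qquad(R\to\infty)
\]
locally uniformly in $\{r>0\}$, where $c\neq0$, and $c_\sigma>0$ depends
only on $\sigma$.
\end{enumerate}
If the horizontal sections of $U$ are nested monotonically in $t$, then
{\rm(a)} or {\rm(b)} holds.
\end{theorem}

Applied to cylinders, this shows that every minimizer in $\R^8$ with
blow-down $E$ is a translate of a leaf. We do not decide whether case (c),
which contains no graphs, occurs. We have not optimized $\kappa$ in
\eqref{eq:profile}.

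\subsection{Relation with earlier work}

For the classical perimeter, the foliation is due to \cite{BDG,HS} and its
uniqueness among hypersurfaces asymptotic to the cone to Simon and Solomon
\cite{SS}. The classical counterpart of Theorem~\ref{thm:main}(ii) was
recently proved by Wang \cite{Wang}. An alternative related to
Theorem~\ref{thm:class} appears in \cite{Cyl}. In the fractional setting,
Novaga and Paolini \cite{NP} proved that $E$ is a minimizer for $\sigma$
close to one, and the foliation was obtained in that range in \cite{DPW1}.
Gui, Qian, Wei and Zhao \cite{GQWZ} constructed foliations and entire graphs
for a Lawson cone in $\R^7$ when $\sigma$ is small.

Several ideas below come from the classical theory. The three-annulus
argument modulo rotations goes back to Allard and Almgren \cite{AA} and Simon
\cite{Simon}. The use of the foliation to rule out concentration at the axis
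of a cylindrical cone is due to Sz\'ekelyhidi \cite{Sz}; see also \cite{ES}.
Proving weighted estimates by blow-up is customary in gluing constructions.
The Mellin argument of Section~\ref{sec:jacobi} extends the radial one in
\cite[Section 2]{DPW1}. The way we exclude complex indicial roots is
familiar for L\'evy processes with completely monotone jumps \cite{Rogers}.

\subsection{Outline of the proof}

The main difficulty is the axis $\{r=0\}$. Near it a minimizer is not a
graph over the cylinder, and whatever happens there enters the equation at
every other point. We measure the distance between two minimizers with a
weight $r^{b}$, where $b>m_\sigma$. If the weighted distance were largest
near the axis, a blow-up would give a perturbation of a leaf cylinder which
decays faster than $r^{-m_\sigma}$. Sliding the leaves shows that no such
perturbation exists.

The behavior at infinity is therefore governed by the Jacobi fields of the
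cylinder, which we list. A quadratic estimate for the equation gives the
leading term of $h_U$ with a power remainder. Suppose that this term is
$tr^{-m_\sigma}$. The only Jacobi field of smaller degree is
$r^{-m_\sigma}$, and it can be removed by matching two surfaces at one point.
Matching with a leaf cylinder at a large height gives \eqref{eq:profile}.
Matching with a vertical translate of the graph of $F_\sigma$, followed by
sliding, gives uniqueness.

\subsection{Organization of the paper}

Section~\ref{sec:jacobi} treats the linear problem and the expansion of the
height. Section~\ref{sec:leaf} constructs the leaves, and
Section~\ref{sec:axis} proves the estimates near the axis.
Section~\ref{sec:infinity} determines the behavior at infinity.
Section~\ref{sec:unique} completes the proofs of both theorems.

\subsection{Notation and analytic conventions}

We fix $\sigma$ and write $m=m_\sigma$, $p=p_\sigma$ and
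$F_\infty=F_{\infty,\sigma}$. Constants may depend on $\sigma$, and $\kappa$
denotes a positive exponent which may decrease from line to line. For
$X=(x,t)\in\R^9$ put
\[
\jb X=1+|X|,\qquad K(X)=|X|^{-9-\sigma},\qquad
\Sigma=(\cC\setminus\{0\})\times\R,\qquad \beta=\tfrac52 .
\]
We use the following known facts.
\begin{enumerate}
\item[(M1)] A minimizer has an open representative such that it and its
complement occupy a fixed fraction of every ball centered on the boundary.
Minimizers form a compact class in $L^1_{\rm loc}$. Along a convergent
sequence the closures, complements and boundaries converge locally in the
Hausdorff sense. Blow-ups and blow-downs are cones. A cylinder $G\times\R$
is a minimizer if and only if $G$ is \cite{CRS}.
\item[(M2)] Near a point where the limit boundary is smooth, the boundaries
of a convergent sequence of minimizers are smooth graphs of zero curvature,
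and converge in every $C^j$ \cite{CRS,BFV}.
\item[(M3)] The classical perimeter of a minimizer $M\subset\R^9$ in a ball
of radius $\varrho$ is at most $C\varrho^8$ \cite{CSV}. By (M1) and a
covering argument, the $\delta$-neighborhood of $\partial M$ then has volume
at most $C\delta\varrho^8$ in that ball.
\item[(M4)] Two minimizers $U\subset M$ with a common boundary point
coincide \cite{DSV}.
\end{enumerate}

Normals point inward. Thus $\nu=(-u,v)/r$ on $\cC$. The derivative of the
curvature under the displacement $f\nu$ is $2\J_Mf$, where
\[
\J_Mf(X)=\PV\int_{\partial M}\big[f(Y)-f(X)\,\nu(X)\cdot\nu(Y)\big]K(X-Y)\dd S_Y ;
\]
see \cite[Proposition B.1]{DDPW}. A \emph{Jacobi field} is a smooth solution
of $\J_Mf=0$ on the regular part of $\partial M$ which is integrable against
$\jb Y^{-9-\sigma}\dd S$. Near a smooth point, $\J_M$ is an elliptic
pseudodifferential operator of order $1+\sigma$, plus a remote integral with
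smooth kernel. Hence the local $C^j$ norms of a Jacobi field are bounded by
its weighted $L^1$ norm. If $\J_Mf$ is only bounded, one has a local
H\"older estimate. The remote part of the term containing $\nu(Y)$ is a
volume integral, by the divergence theorem, so it is continuous under
convergence of minimizers.

For two minimizers $U,M$ define
\[
d_{U,M}(X)=\dist(X,\partial M)\,\chi_{\overline{U\triangle M}}(X),\qquad
\ell_M(X)=r+\dist(X,\partial M).
\]
On $\partial U$ we have $d_{U,M}=\dist(\cdot,\partial M)$. Also
$d_{U,\bE}\le r\le\ell_\bE\le2r$. Suppose that $d_{U,M}\,r^b\le\delta$ in
$B_\varrho$, with $0\le b\le\beta$. Cover each dyadic shell $\{r\asymp s\}$
by $C\varrho/s$ balls of radius $s$ and apply (M3). This gives
\begin{equation}\label{eq:volume}
|(U\triangle M)\cap B_\varrho\cap\{r<\varrho'\}|\le C\delta\varrho\,(\varrho')^{7-b}
\qquad(\varrho'\le\varrho).
\end{equation}

\begin{lemma}\label{lem:lin}
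Let $U,M$ be minimizers whose boundaries are graphs in $B_2(X_0)$, with
fixed bounds in every $C^j$. Suppose that $\partial U$ is there the normal
graph over $\partial M$ of a function $f$ of small $C^1$ norm. Put
\[
\delta=\|f\|_\infty+\int_{U\triangle M}\jb{Y-X_0}^{-9-\sigma}\dd Y .
\]
Then $\|f\|_{C^j(B_1(X_0))}\le C_j\delta$. Let $\eta$ be a cutoff supported
in $B_1(X_0)$ and equal to one in $B_{1/2}(X_0)$, and let $M'$ be the
deformation of $M$ by $\eta f\nu$. If $\delta$ is small, then on
$\partial M\cap B_{1/4}(X_0)$
\begin{equation}\label{eq:lin}
\Big|\J_M(\eta f)(X)+\int(\chi_{M'}-\chi_U)(Y)K(X-Y)\dd Y\Big|\le C\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $M$ and $U$ locally as the subgraphs of $g_0$ and $g_1$. Put
$\varphi=g_1-g_0$ and $g_s=g_0+s\varphi$. Split $K=K_1+K_2$, where $K_1$ is
$K$ times a radial cutoff of small support, and let $T_U=(1-2\chi_U)*K_2$.
Integrating in the last variable and subtracting the two equations, we get
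\[
2\PV\int_{\R^8}[\varphi(y+z)-\varphi(y)]
\int_0^1K_1\big(z,g_s(y+z)-g_s(y)\big)\dd s\dd z
=T_U(y,g_1(y))-T_M(y,g_0(y)).
\]
The right side is a smooth multiple of $\varphi(y)$ plus
$(T_U-T_M)(y,g_1(y))$, and the last term is $O(\delta)$ in every $C^j$. The
kernel on the left is $|z|^{-9-\sigma}$ times a smooth function of
$(y,|z|,z/|z|)$, which is positive and even at $|z|=0$. It defines an
elliptic pseudodifferential operator with uniform bounds. Its interior
estimate proves the first assertion.

Let $\tilde X=X+f(X)\nu(X)$. Taylor's formula gives
$H^\sigma_{M'}(\tilde X)=2\J_M(\eta f)(X)+O(\|f\|_{C^3}^2)$. Indeed, after
subtraction of the tangent half-space, the second variation has the radial
majorant $C\|f\|^2_{C^3}s^{-\sigma}\dd s$ near $X$ and a smooth kernel
elsewhere. Finally,
\[
0=H_U^\sigma(\tilde X)=H^\sigma_{M'}(\tilde X)
+2\int(\chi_{M'}-\chi_U)(Y)K(\tilde X-Y)\dd Y .
\]
Replacing $\tilde X$ by $X$ in this integral costs $O(\delta^2)$.
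\end{proof}

\begin{lemma}\label{lem:compact}
Let $U_k,M_k$ be minimizers with $M_k\to M$, where $\partial M$ is smooth in
$\{r>0\}$. Suppose that $\delta_k\to0$ and
\[
d_{U_k,M_k}\,r^b\le C\delta_k\jb X^{b+\mu},\qquad
0\le b\le\beta,\quad -b\le\mu<1+\sigma .
\]
Then the normal heights of $\partial U_k$ over $\partial M_k$, divided by
$\delta_k$, converge along a subsequence to a Jacobi field on
$\partial M\cap\{r>0\}$. The convergence is smooth on compact subsets.
\end{lemma}

\begin{proof}
We have $U_k\to M$, so (M2) applies to both sequences. By
\eqref{eq:volume}, the integral of $\jb Y^{-9-\sigma}$ over
$U_k\triangle M_k$ is $O(\delta_k)$. The region $|Y|>\varrho$ contributes at
most $C\delta_k\varrho^{\mu-1-\sigma}$, and $B_\varrho\cap\{r<\varrho'\}$ at
most $C_\varrho\delta_k(\varrho')^{7-b}$. Lemma~\ref{lem:lin}, applied in
small balls, gives compactness. The last two bounds allow us to pass to the
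limit in \eqref{eq:lin} divided by $\delta_k$.
\end{proof}

In particular, the normal components of translations and rotations are
Jacobi fields on $\Sigma$.

\section{Jacobi fields on the cylindrical cone}\label{sec:jacobi}

We write $\J=\J_\bE$. On functions independent of $t$, this operator is a
positive multiple of the Jacobi operator $\J_\cC$ of the cone, whose kernel
is $|x-y|^{-8-\sigma}$.

\subsection{The equation on the cone}

Write the points of $\cC$ as $r(\xi,\eta)/\sqrt2$ with $\xi,\eta\in S^3$. Put
\[
k_\sigma=4+\tfrac\sigma2,\qquad b_*=3-\tfrac\sigma2>\beta,\qquad
T=\tfrac12(\xi\cdot\xi'+\eta\cdot\eta').
\]
Let $Y_{jl}$ be a product of spherical harmonics of degrees $j$ in $\xi$ and
$l$ in $\eta$. It is an eigenfunction of the integral operator on the link
with kernel $(2\cosh s-2T)^{-k_\sigma}$. Call the eigenvalue $K_{jl}(s)$.
The substitution $|y|=re^s$ gives
$\J_\cC(r^{-z}Y_{jl})=I_{jl}(z)r^{-z-1-\sigma}Y_{jl}$ for
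$-1-\sigma<\Re z<7$, where
\begin{align}
I_{jl}(z)-I_{jl}(b_*)&=\int_\R K_{jl}(s)\big[\cosh((b_*-z)s)-1\big]\dd s,
\label{eq:symbol}\\
I_{jl}(z)-I_{j'l'}(z)&=\int_\R(K_{jl}-K_{j'l'})(s)\cosh((b_*-z)s)\dd s .
\label{eq:symbol2}
\end{align}
Here $K_{jl}(s)\asymp|s|^{-2-\sigma}$ near zero, and
$K_{jl}(s)=O(e^{-k_\sigma|s|})$ at infinity.

\begin{lemma}\label{lem:roots}
There is $0<\eps<\min\{\sigma/2,2-m\}$ with the following property. The only
zeros of the functions $I_{jl}$ in the strip $-1-2\eps\le\Re z<b_*$ are
\[
I_{00}(m)=I_{10}(0)=I_{01}(0)=I_{11}(-1)=0,
\]
and they are simple. Moreover $I_{00}(3)<0<I_{00}(m-2)$.
\end{lemma}

\begin{proof}
The generating function of the Gegenbauer polynomials gives
\[
(2\cosh s-2T)^{-k_\sigma}=\sum_{n\ge0}C_n^{k_\sigma}(T)e^{-(n+k_\sigma)|s|}.
\]
Since $k_\sigma>3$, each $C_n^{k_\sigma}$ is a nonnegative combination of the
$C_i^3$ \cite[\S18.18]{DLMF}. It is therefore a positive definite kernel on
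$S^7$, and also on the link. Thus $K_{jl}=\sum c_ne^{-a_n|s|}$ with
$c_n\ge0$ and $a_n=n+k_\sigma$. With $\zeta=b_*-z$, the right side of
\eqref{eq:symbol} equals
\[
\sum_n c_n\Big(\frac{2a_n}{a_n^2-\zeta^2}-\frac2{a_n}\Big).
\]
Its imaginary part has the sign of $\Im\zeta^2$. Hence all zeros with
$-1-\sigma<\Re z<b_*$ are real. On the real interval $I_{jl}'<0$, so there
is at most one zero, and it is simple. The four listed zeros come from
$r^{-m}$, the translations $\xi_i$, $\eta_i$, and the rotations
$r\xi_i\eta_{i'}$. The last assertion follows from monotonicity and the
symmetry $I_{00}(3)=I_{00}(3-\sigma)$.

The kernel $e^{y\xi\cdot\xi'}$ on $S^3$ has eigenvalues proportional to
$\mathrm I_{j+1}(y)/y$, where $\mathrm I_j$ is the modified Bessel function.
Euler's integral for the gamma function then gives
\[
K_{jl}(s)=c\int_0^\infty y^{k_\sigma-3}e^{-2y\cosh s}\,
\mathrm I_{j+1}(y)\,\mathrm I_{l+1}(y)\dd y ,
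\]
with $c>0$ independent of $j,l$. The function $\mathrm I_j(y)$ decreases in
$j$. Also $\mathrm I_1\mathrm I_3<\mathrm I_2^2$, by the product formula
\cite[(10.32.15)]{DLMF}. If $j\ge2$ or $l\ge2$, then \eqref{eq:symbol2}
gives $I_{jl}\le I_{20}<I_{11}$ on the real interval. In particular
$I_{20}(-1)<0$. It suffices to choose $\eps$ with $I_{20}(-1-2\eps)<0$.
\end{proof}

We fix this $\eps$ for the rest of the paper.

\begin{lemma}\label{lem:cone}
A Jacobi field on $\cC$ with $|f|\le Cr^{-\beta}(1+r)^{\beta+1+\eps}$ is a
linear combination of $r^{-m}$, translations and rotations.
\end{lemma}

\begin{proof}
Since $\J_\cC$ commutes with $O(4)\times O(4)$, it is enough to treat
$f=g(r)Y_{jl}$. The scaled derivatives of $g$ obey the same bound. Let $\chi$
be a cutoff vanishing for $r<1$ and equal to one for $r>2$. Define $q$ by
\[
q(r)Y_{jl}=r^{1+\sigma}\J_\cC(\chi f)=-r^{1+\sigma}\J_\cC((1-\chi)f).
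\]
The first expression gives $q=O(r^{1+\sigma})$ at zero, and the second gives
$q=O(r^{-7})$ at infinity, with all scaled derivatives. Thus
$\widehat q(z)=\int_0^\infty q\,r^{z-1}\dd r$ is holomorphic for
$-1-\sigma<\Re z<7$ and decays rapidly on vertical lines.

The Mellin transform of $\chi g$ is $\widehat q/I_{jl}$ on the line
$\Re z=-1-2\eps$. That of $(1-\chi)g$ is $-\widehat q/I_{jl}$ on any line
with $\beta<\Re z<b_*$. By \eqref{eq:symbol}, $\Re I_{jl}\to-\infty$ as
$|\Im z|\to\infty$ between these lines. Mellin inversion and the residue
theorem show that $g$ is a combination of the powers $r^{-z}$, where $z$
runs over the zeros in Lemma~\ref{lem:roots}.
\end{proof}

\subsection{The equation on the cylinder}

\begin{lemma}\label{lem:mp}
Let $G\subset\R^8$ be a minimizer such that $S=\partial G\setminus\{0\}$ is
smooth, and put $M=G\times\R$. Let $Z>0$ be smooth on $S\times\R$ and
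independent of $t$, with $\J_MZ\le0$. Suppose that $g$ is smooth, that
$\J_Mg\ge0$, and that $g^+/Z$ is bounded and tends to zero, uniformly in
$t$, as $x$ leaves the compact subsets of $S$. Then $g\le0$.
\end{lemma}

\begin{proof}
Suppose that $\lambda=\sup g/Z>0$. There are points $X_k$ with
$(\lambda Z-g)(X_k)\to0$ and with $x_k$ in a compact subset of $S$. Let
$\phi_k\ge0$ be bump functions of a fixed small size with $\phi_k(X_k)=1$.
Let $\eta_k\ge0$ be the largest number for which
$W_k=\lambda Z-g-\eta_k\phi_k\ge0$. Then $\eta_k\to0$, and $W_k$ vanishes at
a point $Y_k$ of the support of $\phi_k$. When $x$ lies outside a fixed
compact set, $W_k\ge\lambda Z/2$. Therefore
\[
c\le\int W_k(Y)K(Y_k-Y)\dd S_Y=\J_MW_k(Y_k)\le C\eta_k,
\]
a contradiction.
\end{proof}

On $\Sigma$ we may take $Z=r^{-m}+r^{-3}$, by Lemma~\ref{lem:roots}. The
lemma then applies whenever $g\le Cr^{-b}$ with $m<b<3$.

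Oddness in the vertical increment shows that $tr^{-m}$ is a Jacobi field. It
also gives
\[
\J(t^2r^{-m})=\int_\Sigma(t'-t)^2|y|^{-m}K(X-Y)\dd S_Y=c\,r^{1-m-\sigma},
\qquad Y=(y,t'),\quad c>0 .
\]
Since $I_{00}(m-2)>0$, there is $c_\sigma>0$ for which
$(t^2-c_\sigma r^2)r^{-m}$ is a Jacobi field. Let $\cK$ be the space spanned
by the following homogeneous fields, listed by increasing degree.
\[
\begin{array}{c|ccccc}
\hbox{field}& r^{-m}& tr^{-m}& x_0\cdot\nu\ \ (x_0\in\R^8)&
(t^2-c_\sigma r^2)r^{-m}&\hbox{rotations of }\R^9\\ \hline
\hbox{degree}& -m&1-m&0&2-m&1
\end{array}
\]
An element of degree $j$ is bounded by $Cr^{-2}|X|^{2+j}$.

\begin{proposition}\label{prop:liouville}
Let $f$ be a Jacobi field on $\Sigma$ with
$|f|\le Cr^{-\beta}\jb X^{\beta+\mu}$, where $\mu\le1+\eps$. Then $f\in\cK$,
and its components have degree at most $\mu$.
\end{proposition}

\begin{proof}
The second assertion follows from the first, so we take $\mu=1+\eps$.
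Interior estimates at the scale $r$ give
$|\partial_t^jf|\le C_jr^{-j-\beta}\jb X^{\beta+\mu}$. Let $\phi(t)$ be a
Schwartz function whose Fourier transform has compact support in
$\R\setminus\{0\}$. For every $j$ it is the $j$th derivative of a Schwartz
function. Hence the Jacobi field $g=f*_t\phi$ satisfies
\begin{equation}\label{eq:rapid}
|g|\le C_jr^{-j-\beta}\jb X^{\beta+\mu}\qquad\hbox{for all }j\ge0 .
\end{equation}
Suppose that $g\ne0$. Then $N_R=\sup|g|r^\beta(R+|X|)^{-\beta-\mu}$ is at
least $cR^{-\beta-\mu}$. Let $X_R$ be a point where half of this supremum is
exceeded. By \eqref{eq:rapid}, $r_R/(R+|X_R|)\to0$ as $R\to\infty$. The
functions $g(t_Re_9+r_RY)/g(X_R)$ then converge, along a subsequence, to a
nonzero Jacobi field bounded by $2r^{-\beta}$. This contradicts
Lemma~\ref{lem:mp}.

Thus the Fourier transform of $f(x,\cdot)$ is supported at the origin, and
\[
f=\sum_{j=0}^3t^jf_j(x),\qquad |f_j|\le Cr^{-\beta}(1+r)^{\beta+1+\eps-j}.
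\]
Taking differences in $t$ shows that the top coefficient is a Jacobi field
on $\cC$. By Lemma~\ref{lem:cone} and $\eps<2-m$, we have $f_3=0$, and $f_2$
is a multiple of $r^{-m}$. Subtract the corresponding element of $\cK$. Then
$f_1$ is a combination of $r^{-m}$ and of the components $\nu_i$, and
$t\nu_i$ is a rotation field. Subtract again and apply Lemma~\ref{lem:cone}
to $f_0$.
\end{proof}

\subsection{The expansion of the height}

The coordinates $Y+z\nu(Y)$, with $Y\in\Sigma$ and $|z|<r(Y)$, cover almost
all of $\R^9$. Their Jacobian is $(1-z^2/r^2)^3$. Define
\[
h_U(Y)=\int_{-r}^{r}(\chi_\bE-\chi_U)(Y+z\nu)\dd z .
\]
This is the normal height wherever $\partial U$ is a graph over $\Sigma$.
For $-2\le\mu<1$ we say that a minimizer $U$ satisfies $(D_\mu)$ if
\[
d_{U,\bE}\,r^2\le C\jb X^{2+\mu}\qquad\hbox{in }\R^9 .
\]
In that case $|h_U|\le Cr^{-2}\jb X^{2+\mu}$.

\begin{proposition}\label{prop:expansion}
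Let $U$ satisfy $(D_\mu)$. Let $\bar\mu\in[\mu-(1-\mu)/8,\mu)$ be different
from the five degrees in $\cK$. Then there is $P\in\cK$, with components of
degree in $(\bar\mu,\mu]$, such that
\[
|h_U-P|\le Cr^{-\beta}\jb X^{\beta+\bar\mu}\qquad\hbox{on }\Sigma .
\]
\end{proposition}

\begin{proof}
After increasing $\mu$ slightly, we may assume that $\mu$ is not a degree
and that $\bar\mu\ge\mu-\kappa_0$, where $\kappa_0=(1-\mu)/7$. Write $h=h_U$
and $\delta(X)=r^{-3}\jb X^{2+\mu}$. We first show that
\begin{equation}\label{eq:quadratic}
|\J h(X)|\le Cr^{-\sigma}\delta(X)^2\qquad\hbox{wherever $\delta(X)$ is small}.
\end{equation}
Rescale by $r(X)$ about $(0,t)$. The new set satisfies
$d\,r^2\le C\delta\jb Y^{2+\mu}$ with $\delta=\delta(X)$, and
Lemma~\ref{lem:lin} applies near the new position of $X$. Write the integral
in \eqref{eq:lin} in normal coordinates, and replace
$K(X-Y-z\nu)(1-z^2/r^2)^3$ by $K(X-Y)$. The expression in \eqref{eq:lin}
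becomes $\J h(X)$. The error in this replacement is at most
\[
C\int_\Sigma r^{-1}\big(\delta r^{-2}\jb Y^{2+\mu}\big)^2\jb Y^{-9-\sigma}\dd S_Y
\le C\delta^2,
\]
since the radial measure is $r^6\dd r$ and $\mu<1$. This proves
\eqref{eq:quadratic}.

For $R\ge1$ let $A_R=\Sigma\cap\{R<r<2R,\ |t|<R\}$. Let $P_R$ be the
orthogonal projection of $h$, in $L^2(A_R)$, onto the part of $\cK$ of degree
less than $\mu$. Its coefficients of degree $j$ are $O(R^{\mu-j})$, so
\begin{equation}\label{eq:crude}
|h-P_R|\le Cr^{-2}(R+|X|)^{2+\mu}.
\end{equation}
We claim that
\begin{equation}\label{eq:NR}
N_R:=\sup|h-P_R|\,r^\beta(R+|X|)^{-\beta-\mu}\le CR^{-\kappa_0}.
\end{equation}
Otherwise $R_k^{\kappa_0}N_{R_k}\to\infty$ for some $R_k\to\infty$. Choose
$X_k$ where half of the supremum is exceeded. Put $\varrho_k=R_k+|X_k|$ and
$\lambda_k=r_k/\varrho_k$. By \eqref{eq:crude},
$N_{R_k}\le C\lambda_k^{1/2}$, so $\lambda_k\ge R_k^{-2\kappa_0}$ for large
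$k$. Consider
\[
f_k(Y)=\frac{(h-P_{R_k})(t_ke_9+r_kY)}{(h-P_{R_k})(X_k)} .
\]
For $Y$ in a compact subset of $\Sigma$ we have
$\delta\le C\lambda_k^{-3}\varrho_k^{\mu-1}\le CR_k^{-\kappa_0}$. There
\eqref{eq:quadratic} gives
\[
|\J f_k|\le C\frac{\lambda_k^{-6}\varrho_k^{2\mu-2}}
{N_{R_k}\lambda_k^{-7/2}\varrho_k^{\mu-1}}\le CR_k^{-\kappa_0}.
\]
A subsequence of $f_k$ therefore converges locally uniformly to a nonzero
Jacobi field.

If $\lambda_k\to0$, this field is bounded by $2r^{-\beta}$, contrary to
Lemma~\ref{lem:mp}. Otherwise we rescale by $\varrho_k$ about the origin
instead. We obtain a nonzero Jacobi field with
\[
|f|\le Cr^{-\beta}(\theta+|Y|)^{\beta+\mu},\qquad
\theta=\lim R_k/\varrho_k\in[0,1].
\]
By Proposition~\ref{prop:liouville}, $f\in\cK$ and its components have degree
less than $\mu$. If $\theta=0$, the bound near the origin forces $f=0$. If
$\theta>0$, then $f$ is orthogonal to itself on $A_\theta$, so again $f=0$.
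This proves \eqref{eq:NR}.

It follows that the coefficients of degree $j$ of $P_{2R}-P_R$ are
$O(R^{\bar\mu-j})$. Sum over dyadic $R$. The components of $P_R$ with
$j>\bar\mu$ converge, and we let $P$ be the sum of their limits. All
coefficients of $P_R-P$ are then $O(R^{\bar\mu-j})$. Taking
$R\asymp\jb X$ in \eqref{eq:NR} completes the proof.
\end{proof}

\section{The fractional smoothing of the Simons cone}\label{sec:leaf}

Let $U^0$ be the subgraph of $F^0$, and note that
$|\Theta|\asymp r^m\dist(x,\cC)$. Suppose that $\ell_k\to\infty$ and
$t_k/\ell_k^p\to a\in[0,\infty]$. By \eqref{eq:DPW}, every limit $V$ of
$(U^0-t_ke_9)/\ell_k$ satisfies
\begin{equation}\label{eq:trap}
\{\Theta>Ca\}\times\R\subset V\subset\{\Theta\ge ca\}\times\R .
\end{equation}
In particular $V=\bE$ if $a=0$, and $V$ is empty if $a=\infty$. Negative
values of $a$ are covered by \eqref{eq:sym}.

\begin{proposition}\label{prop:leaf}
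There is a locally Lipschitz function $F_\infty$, homogeneous of degree $p$
and satisfying \eqref{eq:sym}, with the following properties. It is smooth
off $\cC$, and
\begin{equation}\label{eq:Finfty}
F_\infty\asymp\Theta\ \hbox{ in }E,\qquad |\nabla F_\infty|\asymp r^m,\qquad
F_\infty(y+z\nu)=z|y|^m\big(1+O(|z/|y||^\kappa)\big)
\end{equation}
for $y\in\cC$ and $|z|\le|y|/2$. Every $E_a=\{F_\infty>a\}$ is a minimizer,
and $\partial E_a\setminus\{0\}$ carries a Jacobi field
$\zeta_a\asymp r^{-m}$.
\end{proposition}

\begin{proof}
Take $V$ as in \eqref{eq:trap} with $a=1$. As $s\to\infty$, the sets
$V-se_9$ decrease to a cylinder $G\times\R$. The set $G$ is an
$O(4)\times O(4)$-invariant minimizer, and
\begin{equation}\label{eq:G}
\{\Theta>C\}\subset G\subset\{\Theta\ge c\}.
\end{equation}
Thus $G\times\R$ satisfies $(D_{-m})$. Proposition~\ref{prop:expansion} shows
that the height of $\partial G$ is $a_0r^{-m}+O(r^{-m-\kappa})$ at infinity.
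By \eqref{eq:G}, $a_0>0$, and we dilate $G$ so that $a_0=1$. The expansion
may be differentiated, with a smaller $\kappa$, by Lemma~\ref{lem:lin} and
interpolation.

We claim that $\lambda G\subset G$ for all $\lambda>1$. This holds for large
$\lambda$, by \eqref{eq:G}. The height of $\lambda G$ is asymptotic to
$\lambda^pr^{-m}$. Hence the inclusion holds outside a fixed ball when
$\lambda$ ranges over a compact subset of $(1,\infty)$. If it holds
everywhere for some $\lambda>1$, the two boundaries are disjoint by (M4), so
it holds for nearby values as well. The set of admissible $\lambda$ is thus
open and closed in $(1,\infty)$, which proves the claim.

Next let $T$ be a tangent cone to $G$ at $x_0=(u_0,v_0)\in\partial G$. Note
that $v_0\neq0$. The cone $T$ is invariant under translations tangent to the
orbit of $x_0$ and under the stabilizer of $x_0$. By the claim,
$T+sx_0\subset T$ for $s>0$. If $u_0\ne0$, then $T$ is the product of $\R^6$
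and a planar sector. If $u_0=0$, it has the form
$\R^3\times\{(u,y)\in\R^4\times\R:y>c|u|\}$ with $c\in\R$. In both cases $T$
or its complement is convex. Vanishing curvature at a smooth boundary point
forces $T$ to be a half-space. By (M2), $\partial G$ is smooth.

Lemma~\ref{lem:compact}, applied to $\lambda G\times\R$ as
$\lambda\downarrow1$, shows that $\zeta=x\cdot\nu\ge0$ is a Jacobi field on
$\partial G$. At infinity $\zeta\sim pr^{-m}$. A nonnegative Jacobi field
which vanishes at one point vanishes identically, so $\zeta\asymp r^{-m}$.
Together with \eqref{eq:G}, this shows that each ray in $E$ meets
$\partial G$ once, transversally.

Define $F_\infty$ in $E$ to be homogeneous of degree $p$ and equal to one on
$\partial G$. Extend it by \eqref{eq:sym}, with value zero on $\cC$. The
three relations in \eqref{eq:Finfty} follow from \eqref{eq:G}, from Euler's
identity $\zeta|\nabla F_\infty|=p$ on $\partial G$, and from the expansion
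of the height. The remaining assertions follow by dilation and symmetry,
with $\zeta_0=r^{-m}$.
\end{proof}

We may now use Lemma~\ref{lem:mp} with $Z=\zeta_a$ for $a\ne0$. Hence, on
every leaf cylinder,
\begin{equation}\label{eq:mp}
\J_{\bE_a}g\ge0\ \hbox{ and }\ g\le Cr^{-b}\ \hbox{ with }m<b<3
\qquad\Longrightarrow\qquad g\le0 .
\end{equation}
The next lemma is the nonlinear version of this fact.

\begin{lemma}\label{lem:slide}
If $V$ is a minimizer and $d_{V,\bE_a}\le Cr^{-b}$ for some $b>m$, then
$V=\bE_a$.
\end{lemma}

\begin{proof}
By \eqref{eq:Finfty}, $|F_\infty-a|\le C(1+r)^{m-b}$ on $V\triangle\bE_a$.
Suppose that $a'=\inf_VF_\infty<a$. This infimum is finite, and it is
approached at points $(x_k,t_k)$ with $x_k$ bounded. A subsequence of
$V-t_ke_9$ converges to a minimizer contained in $\bE_{a'}$ and sharing a
boundary point with it. By (M4) the limit is $\bE_{a'}$, which contradicts
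the decay of $|F_\infty-a|$. Thus $V\subset\bE_a$. The same argument applies
to the complements.
\end{proof}

\section{Estimates near the axis}\label{sec:axis}

\subsection{Non-concentration}

Let $b\in\{2,\beta\}$. Consider minimizers $U_k,M_k$, radii $R_k>0$ and
weights $\omega_k(\varrho)>0$. We assume that $\omega_k$ is nondecreasing and
that $\varrho^{-b-1-\eps}\omega_k(\varrho)$ is nonincreasing. Put
\begin{equation}\label{eq:Nk}
N_k=\sup_{X\in\R^9}\frac{d_{U_k,M_k}(X)\,\ell_{M_k}(X)^b}{\omega_k(R_k+|X|)} .
\end{equation}
When $0<N_k<\infty$, let $X_k=(x_k,t_k)$ be any point where the quotient is
at least $N_k/2$, and write
\[
\ell_k=\ell_{M_k}(X_k),\qquad\varrho_k=R_k+|X_k|,\qquad
\widetilde M_k=(M_k-t_ke_9)/\ell_k .
\]
The boundary of $\widetilde M_k$ meets $\overline B_1$. We will use the
following condition.
\begin{enumerate}
\item[(L)] $0<N_k<\infty$, and all subsequential limits of $\widetilde M_k$
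are leaf cylinders.
\end{enumerate}
The second requirement is automatic if the $M_k$ are leaf cylinders.

\begin{proposition}\label{prop:axis}
Under condition {\rm(L)}, $\liminf\ell_k/\varrho_k>0$.
\end{proposition}

\begin{proof}
Suppose that $\ell_k/\varrho_k\to0$ and $\widetilde M_k\to\bE_a$ along a
subsequence. Put $\widetilde U_k=(U_k-t_ke_9)/\ell_k$ and
$\delta_k=d_{U_k,M_k}(X_k)/\ell_k\le1$. The conditions on $\omega_k$ give
\[
d_{\widetilde U_k,\widetilde M_k}(Y)\,r^b
\le2\delta_k\big(1+\ell_k|Y|/\varrho_k\big)^{b+1+\eps}.
\]
Every limit $V$ of $\widetilde U_k$ thus satisfies $d_{V,\bE_a}\le2r^{-b}$,
and $V=\bE_a$ by Lemma~\ref{lem:slide}. At the point $Y_k=(x_k/\ell_k,0)$ we
have $d_{\widetilde U_k,\widetilde M_k}=\delta_k$ and $|Y_k|=1-\delta_k$.
Hence $\delta_k\to0$, by (M1). Lemma~\ref{lem:compact} now gives a Jacobi
field on $\partial\bE_a\cap\{r>0\}$ with $|f|\le2r^{-b}$, and $|f|\ge1$ at a
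limit point of the $Y_k$. This contradicts \eqref{eq:mp}.
\end{proof}

\begin{corollary}\label{cor:axis}
There are $c_0,C>0$ such that, for every minimizer $U$, every $R>0$ and
$\mu_*\in\{1,1+\eps\}$,
\begin{equation}\label{eq:axis}
\sup_{\R^9}\frac{d_{U,\bE}\,r^2}{(R+|X|)^{2+\mu_*}}
\le C\sup_{r\ge c_0(R+|X|)}\frac{d_{U,\bE}\,r^2}{(R+|X|)^{2+\mu_*}} .
\end{equation}
Let $-2\le\mu<1$. If $d_{U,\bE}=O(|X|^\mu)$ as $|X|\to\infty$ in the region
$r\ge c_0|X|$, then $U$ satisfies $(D_\mu)$.
\end{corollary}

\begin{proof}
The suprema are finite since $d_{U,\bE}\le r$. Inequality \eqref{eq:axis}
follows by contradiction from Proposition~\ref{prop:axis} with $M_k=\bE$.
Under the last hypothesis, its right side for $\mu_*=1$ is $O(R^{\mu-1})$ as
$R\to\infty$. Thus $d_{U,\bE}\,r^2\le CR^{2+\mu}$ in $B_R$.
\end{proof}

\subsection{Matching at one point}

The next lemma is used to check that $N_k$ is finite.

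\begin{lemma}\label{lem:finite}
Let $U$ and $M$ satisfy $(D_\mu)$. Suppose that
$|h_U-h_M|\le Cr^{-\beta}\jb X^{\beta+\bar\mu}$, where
$\bar\mu\ge\mu-(1-\mu)/6$. Then
$d_{U,M}\,\ell_M^\beta\le C\jb X^{\beta+\bar\mu}$. In particular this holds
with $\bar\mu=\mu$.
\end{lemma}

\begin{proof}
Let $X\in\overline{U\triangle M}$ with $|X|$ large. Put
$r_0=A|X|^{(2+\mu)/3}$, with $A$ a large constant. If $r\ge r_0$, both
boundaries are normal graphs over $\Sigma$ near $X$, by (M2). Then
$\ell_M\le2r$, and $d_{U,M}(X)$ is at most the value of $|h_U-h_M|$ at the
projection of $X$. If $r\le r_0$, the graphical part of $\partial M$ contains
a point within distance $Cr_0$ of $X$. Hence
\[
d_{U,M}\,\ell_M^\beta\le Cr_0^{7/2}\le C|X|^{\beta+\mu-(1-\mu)/6}.\qedhere
\]
\end{proof}

Fix a unit vector $x_*\in\cC$. When $U/R$ is close to $\bE$, we denote by
$Q_R(U)$ the point of $\partial U$ lying over $(Rx_*,0)\in\Sigma$.

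\begin{proposition}\label{prop:match}
Let $-m<\mu<1-m$ and $R_k\le L_k\le\infty$. In \eqref{eq:Nk} take
\[
b=\beta,\qquad\omega_k(\varrho)=\varrho^{\beta+\mu}(1+\varrho/L_k).
\]
Assume {\rm(L)}. Assume also that $U_k/s_k\to\bE$ and $M_k/s_k\to\bE$
whenever $s_k\ge R_k$, and that $Q_{R_k}(U_k)\in\partial M_k$. Then
$\liminf\varrho_k/L_k>0$. In particular these hypotheses cannot hold with
$L_k\equiv\infty$.
\end{proposition}

\begin{proof}
Suppose that $\varrho_k/L_k\to0$ along a subsequence, and rescale by
$\varrho_k$. Both sets converge to $\bE$, so
$\delta_k=d_{U_k,M_k}(X_k)/\varrho_k\to0$. By Proposition~\ref{prop:axis},
$X_k/\varrho_k$ stays away from the axis. Lemma~\ref{lem:compact} gives a
nonzero Jacobi field on $\Sigma$ with
\[
|f|\le Cr^{-\beta}(\theta+|Y|)^{\beta+\mu},\qquad\theta=\lim R_k/\varrho_k .
\]
By Proposition~\ref{prop:liouville}, $f=cr^{-m}$ with $c\neq0$. If
$\theta=0$, this contradicts the bound near the origin, since $\mu>-m$. If
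$\theta>0$, the matching condition gives $f(\theta x_*,0)=0$, which is also
a contradiction.
\end{proof}

\begin{corollary}\label{cor:leaf}
A minimizer $U$ satisfying $(D_\mu)$ for some $\mu<1-m$ is a leaf cylinder.
\end{corollary}

\begin{proof}
We may assume that $\mu>-m$. Let $R_k\to\infty$, and let $M_k=\bE_{a_k}$ be
the leaf cylinder whose boundary contains $Q_{R_k}(U)$. Then
$a_k=O(R_k^{m+\mu})=o(R_k^p)$, so $M_k/s_k\to\bE$ whenever $s_k\ge R_k$. Take
$U_k=U$ and $L_k=\infty$. Lemma~\ref{lem:finite} gives $N_k<\infty$. By
Proposition~\ref{prop:match}, $N_k=0$ for some $k$, and then $U=M_k$.
\end{proof}

\begin{corollary}\label{cor:geometry}
Suppose that $\ell_k\to\infty$ and that the boundaries of
$(U^0-t_ke_9)/\ell_k$ meet $\overline B_1$. Then every subsequential limit of
these sets is a leaf cylinder.
\end{corollary}

\begin{proof}
The limit $V$ has nonempty boundary, so $t_k/\ell_k^p$ is bounded by
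\eqref{eq:trap}. The same inclusions give $d_{V,\bE}\le Cr^{-m}$. Hence $V$
satisfies $(D_{-m})$, and Corollary~\ref{cor:leaf} applies.
\end{proof}

\section{The behavior at infinity}\label{sec:infinity}

\subsection{Uniqueness of the blow-down}

\begin{proposition}\label{prop:rate}
If one blow-down of a minimizer $U$ is $\bE$, then $U$ satisfies $(D_\mu)$
for some $\mu<1$.
\end{proposition}

\begin{proof}
Put
\[
\|U\|=\sup d_{U,\bE}\,r^2\jb X^{-3-\eps},\qquad
\cE_U(R)=\min_{g\in SO(9)}\|g(U/R)\| .
\]
Since $d_{U,\bE}\le r$, the expression in the first supremum is uniformly
small at infinity. By (M1), $\cE_U(R)$ is continuous in $U$ and $R$. We claim
that there are $\vartheta\in(0,1)$ and $\delta>0$ such that, for all
minimizers,
\begin{equation}\label{eq:three}
0<\cE_U(R)\le\delta,\quad\cE_U(\vartheta R)\ge\cE_U(R)
\qquad\Longrightarrow\qquad\cE_U(\vartheta^2R)\ge2\cE_U(\vartheta R).
\end{equation}

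Fix a small $\vartheta$, and suppose that \eqref{eq:three} fails for every
$\delta$. After scaling and rotating, we have counterexamples $U_k$ with
$R=1$ and $\delta_k=\cE_{U_k}(1)=\|U_k\|\to0$. By Lemma~\ref{lem:compact} and
Proposition~\ref{prop:liouville}, a subsequence of $h_{U_k}/\delta_k$
converges to an element of $\cK$ with universally bounded coefficients. We
remove its component of degree one by rotating $U_k$ through an angle at most
$C\delta_k$, and we call the new limit $f$. We still have
$\|U_k\|\le C\delta_k$. Indeed, at each point either the new value of
$d_{U_k,\bE}$ is at most $2C\delta_k|X|$, or the rotation changes this
distance and $r$ by a factor at most two.

Choose a Euclidean norm on $\cK$ for which different degrees are orthogonal.
Let $n(\lambda)$ be the norm of $f_\lambda=\lambda^{-1}f(\lambda\,\cdot)$.
The components of $f$ have degree at most $2-m$, so
\begin{equation}\label{eq:n}
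n(\vartheta^2)\ge\vartheta^{1-m}n(\vartheta).
\end{equation}
For fixed $\lambda\in(0,1)$ we have, with constants independent of $\lambda$,
\begin{equation}\label{eq:twosided}
c\,n(\lambda)-o(1)\le\cE_{U_k}(\lambda)/\delta_k
\le C\,n(\lambda)+C\lambda^\eps+o(1).
\end{equation}
For the upper bound, apply \eqref{eq:axis} to $U_k/\lambda$ with $R=1$ and
$\mu_*=1+\eps$. In the supremum on the right, the points with
$|X|\le1/\lambda$ form a compact set away from the axis and contribute
$(Cn(\lambda)+o(1))\delta_k$. The others contribute
$C\lambda^\eps\delta_k$, because $\|U_k\|\le C\delta_k$.

For the lower bound, let $g_k$ realize $\cE_{U_k}(\lambda)$, which is
$O(\delta_k)$. Composing with a symmetry of $\bE$, we may write
$g_k=\exp A_k$, where $A_k\to0$ is orthogonal to the Lie algebra of the
stabilizer of $\bE$. On this orthogonal complement the map
$A\mapsto AX\cdot\nu$ is injective. The heights of $U_k/\lambda$ and of
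$g_kU_k/\lambda$ are both $O(\delta_k)$, so $A_k=O(\delta_k)$. The heights of
$g_kU_k/\lambda$, divided by $\delta_k$, therefore subconverge to $f_\lambda$
plus a rotation field. This sum has norm at least $n(\lambda)$, which proves
\eqref{eq:twosided}.

Choose $\vartheta$ with $C\vartheta^\eps\le1/2$ and $c\vartheta^{1-m}>4C$.
Since $\cE_{U_k}(\vartheta)\ge\delta_k$, we get
$1\le\limsup\cE_{U_k}(\vartheta)/\delta_k\le2Cn(\vartheta)$. Now \eqref{eq:n}
and \eqref{eq:twosided} give $\cE_{U_k}(\vartheta^2)\ge2\cE_{U_k}(\vartheta)$
for large $k$. This contradiction proves \eqref{eq:three}.

For a minimizing cone, $\cE$ is constant, so by \eqref{eq:three} its value
does not lie in $(0,\delta]$. For the given $U$ we have
$\liminf_{R\to\infty}\cE_U(R)=0$, and all blow-downs are cones. By
continuity, $\cE_U(R)\to0$. If $\cE_U$ vanishes somewhere, then $U=\bE$.
Otherwise put $\cE_j=\cE_U(\vartheta^{-j})$. There are arbitrarily large $j$
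with $\cE_{j-1}\ge\cE_j$. Downward induction with \eqref{eq:three} gives
$\cE_{i-1}\ge2\cE_i$ for all large $i$. Thus $\cE_j\le C2^{-j}$.

Since $d^3\le d\,r^2$, there are rotations $\bE^j$ of $\bE$ with
$|(\vartheta^jU\triangle\bE^j)\cap B_1|\le C2^{-j/3}$. These cones form a
geometrically convergent sequence in $L^1(B_1)$, and the limit must be $\bE$.
Hence $|(U\triangle\bE)\cap B_R|\le CR^{9-9\kappa}$ for $R\ge1$. The density
estimates in (M1) give $d_{U,\bE}\le C\jb X^{1-\kappa}$, and
$(D_{1-\kappa})$ follows.
\end{proof}

\subsection{The leading term}

\begin{proposition}\label{prop:leading}
Suppose that $U$ satisfies $(D_\mu)$ for some $\mu<1$ and is not a leaf
cylinder. Then there is a nonzero homogeneous $P\in\cK$, of degree
$\mu_0\in\{1-m,0,2-m\}$, such that $U$ satisfies $(D_{\mu_0})$ and
\begin{equation}\label{eq:leading}
|h_U-P|\le Cr^{-\beta}\jb X^{\beta+\mu_0-\kappa}.
\end{equation}
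\end{proposition}

\begin{proof}
Let $\mu_0$ be the infimum of the exponents $\mu$ for which $(D_\mu)$ holds.
By Corollary~\ref{cor:leaf}, $\mu_0\ge1-m$. Apply
Proposition~\ref{prop:expansion} with $\bar\mu<\mu_0<\mu$ so close together
that $[\bar\mu,\mu]$ contains no degree other than possibly $\mu_0$. If
$P=0$, Corollary~\ref{cor:axis} gives $(D_{\bar\mu})$, which is impossible.
Thus $P$ is nonzero and has degree $\mu_0$. The same corollary then gives
$(D_{\mu_0})$.
\end{proof}

We call $P$ the \emph{leading term} of $U$. By \eqref{eq:DPW},
$|\Theta|\le C(1+|t|)$ on $U^0\triangle\bE$. Thus $U^0$ satisfies
$(D_{1-m})$, and its leading term is $ctr^{-m}$. Here $c>0$, because the
height of a subgraph is nondecreasing in $t$. Dilation by $\lambda$
multiplies $c$ by $\lambda^m$. We define
\[
F_\sigma(x)=\lambda F^0(x/\lambda),\qquad c\lambda^m=1,\qquad
U_\sigma=\{t<F_\sigma(x)\}.
\]
The leading term of $U_\sigma$ is $tr^{-m}$. The bounds \eqref{eq:DPW} and
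\eqref{eq:trap}, and Corollary~\ref{cor:geometry}, hold for $F_\sigma$ and
$U_\sigma$ as well.

\subsection{The homogeneous profile}

The expansion \eqref{eq:leading} is informative only where $|t|$ is not much
larger than $r$. To obtain \eqref{eq:profile} we must reach the region
$|t|\asymp r^p$.

\begin{proposition}\label{prop:profile}
On $\partial U_\sigma$ we have $|F_\infty(x)-t|\le C\jb X^{1-\kappa}$.
\end{proposition}

\begin{proof}
We may assume that $|X|$ is large. Let $0<\kappa_1\le1/4$ be small. In the
region $r\ge|X|^{1-\kappa_1}$ the boundary is a normal graph over $\Sigma$.
Its height $h$ satisfies, by $(D_{1-m})$ and \eqref{eq:leading},
\[
|h|/r\le C|X|^{-1/4},\qquad
|hr^m-t|\le C(|X|/r)^{\beta-m}|X|^{1-\kappa}.
\]
If $\kappa_1$ is small enough, the last formula in \eqref{eq:Finfty} proves
the assertion in this region.

By symmetry, it remains to consider the points of $\partial U_\sigma$ at a
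large height $T>0$ with $r\le2T^{1-\kappa_1}$. Put
\[
U=U_\sigma-Te_9,\qquad R=T^{1/p+\kappa_1/8},\qquad L=T,\qquad\mu=\tfrac12-m .
\]
Let $M=\bE_a$ be the leaf cylinder whose boundary contains $Q_R(U)$. By
\eqref{eq:DPW}, $|a|\le CT$. Since $T=o(R^p)$, the convergence hypotheses of
Proposition~\ref{prop:match} hold along any sequence $T\to\infty$. The
supremum $N$ in \eqref{eq:Nk} is positive, and it is finite by
Lemma~\ref{lem:finite}.

Consider a point where half of $N$ is exceeded. By
Propositions~\ref{prop:axis} and~\ref{prop:match}, it satisfies
$\ell_M\ge c\varrho$ and $\varrho\ge cT$, where $\varrho=R+|X|$. Since
$\ell_M\le2r+CT^{1/p}$, we also have $r\ge c\varrho$. On $U\triangle M$ we
have $|\Theta|\le C(T+|t|)$. Therefore $d_{U,M}\le C\varrho^{1-m}$ at that
point, and
\[
N\le C\frac{\varrho^{1-m+\beta}}{\varrho^{\beta+\mu}\,\varrho/T}
=CT\varrho^{-1/2}\le CT^{1/2}.
\]

Now let $(x,0)\in\partial U$ with $r\le4T^{1-\kappa_1}$. By \eqref{eq:DPW},
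$r\ge cT^{1/p}$, so $\ell_M\asymp r$ and $R/r\le CT^{\kappa_1/8}$. Also
$R\le T^{1-\kappa_1}$. Consequently
\[
|F_\infty(x)-a|\le Cr^m\,d_{U,M}(x,0)
\le CT^{1/2}(R+r)^{1/2}(1+R/r)^{\beta-m}\le CT^{1-\kappa_1/4}.
\]
Apply this first at a point with $r\ge2T^{1-\kappa_1}$. That point is covered
by the first paragraph, so $|a-T|\le CT^{1-\kappa}$. The same estimate then
proves the assertion at all the remaining points.
\end{proof}

\section{Uniqueness of the graph}\label{sec:unique}

\subsection{A gradient bound}

To convert a normal distance into a vertical one we need a bound on the
slope. Any exponent smaller than $\beta$ will do, and $5m/4<\beta$.

\begin{lemma}\label{lem:gradient}
We have $|\nabla F_\sigma|\le C(1+r)^{5m/4}$.
\end{lemma}

\begin{proof}
The function $w=(1+|\nabla F_\sigma|^2)^{-1/2}$ is a positive Jacobi field on
$\partial U_\sigma$ \cite{CC}. By Corollary~\ref{cor:geometry} and (M2), this
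surface has uniformly smooth charts of radius $cr$ in the region $r\ge1$.

Rescale such a chart, centered at $X$, by $r$. Let $\phi$ be a bump function
in it with $\phi(X)=1$. Let $\eta\le w(X)$ be the largest number with
$w\ge\eta\phi$, and let $Y_0$ be a contact point. Then
\[
\int(w-\eta\phi)(Y)K(Y_0-Y)\dd S_Y=-\eta\J\phi(Y_0)\le Cw(X).
\]
Scaling back, we obtain
\begin{equation}\label{eq:harnack}
r^{1+\sigma}\int_{\partial U_\sigma}\frac{w(Y)\dd S_Y}{(r+|Y-X|)^{9+\sigma}}
\le Cw(X)\qquad(r=r(X)\ge1).
\end{equation}
In particular $w\ge c\jb X^{-10}$. Hence, for $s>0$, the function
\[
w\,(1+r)^{m-1/4}\big(\jb X^{1/4}+s\jb X^{11}\big)
\]
attains its minimum on $\partial U_\sigma$ at some point $X_s$.

Suppose that these minima tend to zero as $s\to0$. Then $r_s\to\infty$. By
Lemma~\ref{lem:compact}, $R^{m-1}h_{U_\sigma}(R\,\cdot)\to tr^{-m}$ in
$C^1_{\rm loc}(\Sigma)$. Thus $w\asymp r^{-m}$ at infinity in every region
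$r\ge c|X|$, and so $r_s/|X_s|\to0$. Rescale by $r_s$ about $t_se_9$. Along a
sequence, the sets converge to some $\bE_a$, by
Corollary~\ref{cor:geometry}. By \eqref{eq:harnack} and interior estimates,
$w/w(X_s)$ converges locally smoothly in $\{r>0\}$ to a function $\tilde w$.
Fatou's lemma and the minimality of $X_s$ give
\[
\J_{\bE_a}\tilde w\le0,\qquad\tilde w\ge r^{1/4-m}.
\]
For every $A>0$, the subsolution $A\zeta_a-\tilde w$ is bounded above by
$C_Ar^{-2}$. By \eqref{eq:mp}, $\tilde w\ge A\zeta_a$ for all $A$, which is
absurd.

The minima are therefore bounded away from zero, and
$w\ge c(1+r)^{1/4-m}\jb X^{-1/4}$. Since $\jb X\le C(1+r)^{1+m}$ on
$\partial U_\sigma$, the lemma follows.
\end{proof}

\subsection{Comparison with vertical translates}

\begin{proposition}\label{prop:unique}
A minimizer $U$ with leading term $tr^{-m}$ is a vertical translate of
$U_\sigma$.
\end{proposition}

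\begin{proof}
Each set $M^\tau=U_\sigma+\tau e_9$ satisfies $(D_{1-m})$ and
\eqref{eq:leading} with $P=tr^{-m}$, for an exponent $\kappa$ independent of
$\tau$. By Lemma~\ref{lem:finite}, there is $\mu\in(-m,1-m)$ such that
\[
N(R,\tau)=\sup d_{U,M^\tau}\,\ell_{M^\tau}^\beta\,(R+|X|)^{-\beta-\mu}<\infty
\qquad\hbox{for all }R\ge1,\ \tau\in\R .
\]
For large $R$ choose $\tau_R$ with $Q_R(U)\in\partial M^{\tau_R}$. Since
$Q_R(U)$ is within $CR^{1-m}$ of $\Sigma$, \eqref{eq:DPW} gives
$\tau_R=O(R)$. By \eqref{eq:trap}, $M^{\tau_R}/s\to\bE$ when
$s\ge R\to\infty$.

We claim that $R^{\beta+\mu}N(R,\tau_R)$ stays bounded as $R\to\infty$.
Otherwise it tends to infinity along a sequence $R_k$. In the notation of
\eqref{eq:Nk},
\[
\ell_k^{1+\beta}\ge\tfrac12N_kR_k^{\beta+\mu}\longrightarrow\infty .
\]
Corollary~\ref{cor:geometry} then gives condition (L). This contradicts
Proposition~\ref{prop:match} with $L_k=\infty$, and proves the claim.

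Thus $d_{U,M^{\tau_R}}\,\ell_{M^{\tau_R}}^\beta\le C$ in $B_R$. A fixed point
of $\partial U$ stays within a bounded distance of $\partial M^{\tau_R}$, so
$\tau_R$ is bounded. Let $\tau$ be a subsequential limit. After a vertical
translation of $U$ we may assume that $\tau=0$, and then
\[
d_{U,U_\sigma}\le C(1+r)^{-\beta}\qquad\hbox{in }\R^9 .
\]
By Lemma~\ref{lem:gradient},
\[
|t-F_\sigma(x)|\le C(1+r)^{5m/4-\beta}\qquad\hbox{on }U\triangle U_\sigma ,
\]
and the exponent is negative. Suppose that $\tau'=\sup_U(t-F_\sigma)>0$. This
supremum is finite and is attained on $\partial U$. Then $U\subset M^{\tau'}$
and the two sets have a common boundary point. By (M4) they coincide,
contrary to the last estimate. Hence $U\subset U_\sigma$. The same argument
for the complements gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Proposition~\ref{prop:rate}, $U$ satisfies $(D_\mu)$ for some $\mu<1$. In
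particular its blow-down is unique. If $U$ is not a leaf cylinder, it has a
leading term $P$, by Proposition~\ref{prop:leading}. If $P$ has degree $2-m$,
then (c) holds.

Suppose that $P=x_0\cdot\nu$. In each region $r\ge c|X|$, the translate
$\Sigma+(x_0,0)$ has height $x_0\cdot\nu+O(|X|^{-1})$. Hence $U-(x_0,0)$ has
height $O(|X|^{-\kappa})$ there, and it satisfies $(D_{-\kappa})$ by
Corollary~\ref{cor:axis}. This set is either a leaf cylinder, which gives
(a), or it has a leading term of degree $1-m$.

It remains to treat $P=ctr^{-m}$. After a dilation, and the reflection
$t\mapsto-t$ if $c<0$, we have $c=1$. Proposition~\ref{prop:unique} gives
(b).

If the sections of $U$ are nested, then $h_U$ is monotone in $t$, and so is
$P$. This excludes (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:profile} gives
$|F_\sigma-F_\infty|\le C(1+|x|+|F_\sigma|)^{1-\kappa}$. This implies
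$|F_\sigma|\le C(1+|x|+|F_\infty|)$, and (i) follows.

For (ii), apply Theorem~\ref{thm:class} to the subgraph $U$ of $F$. It is not
a cylinder and its sections are nested, so (b) holds. No reflection occurs,
since $U$ is a subgraph.

For (iii), let $V$ be a blow-down of the subgraph $U$. It is a minimizing
cone with $0\in\partial V$, and
\[
V-se_9\subset V\quad(s>0),\qquad E\times(-\infty,0)\subset V .
\]
Suppose that $V-e_9\ne V$. By (M4), $-e_9\in V$ and $e_9\notin\overline V$.
Thus $V$ is the subgraph of a function bounded by $C|x|$. A locally bounded
function whose subgraph is a minimizer is smooth \cite[Theorem 1.1]{CC}, so
$V$ is a half-space. By (M2), the second fundamental form of $\partial U$ is
$o(1/R_k)$ in $B_{R_k}$ for a sequence $R_k\to\infty$. Hence $F$ is affine.
It is bounded from below on the open cone $E=-E$, so it is constant, contrary
to the hypothesis.

Therefore $V$ is a vertical cylinder. It contains $\bE$, and (M4) gives
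$V=\bE$. Now (ii) applies. If $x_0\ne0$, choose $y\in\cC\setminus\{0\}$ with
$x_0\cdot\nu(y)>0$. Then $\Theta(Ry-x_0)\to-\infty$ as $R\to\infty$. By
\eqref{eq:DPW} and \eqref{eq:sym}, $F(Ry)\to-\infty$. This is impossible
because $Ry\in\overline E$. Hence $x_0=0$.
\end{proof}

\end{document}
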